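# The Dehn function of Thompson's group V is O(n² log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dehn function of Thompson's group $V$ is $O(n^2\log n)$. The best previous bound was $O(n^6)$. In particular, the isoperimetric exponent of $V$ is exactly $2$. More precisely, a loop of length $n$ carried by trees with $N$ leaves has area $O(nN\log N)$, and this is sharp for $n\ge N\log N$. We also prove that all Higman–Thompson groups $V_{d,r}$ have equivalent Dehn functions.

## 1. Introduction

Write $\delta_G$ for the Dehn function of a finitely presented group $G$. As usual, $f\preceq g$ means $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ means $f\preceq g\preceq f$.

Thompson's groups $F$ and $T$ have quadratic Dehn functions, by Guba [G2] and Migliorini [M] respectively. The same is conjectured for $V$; see [M, W]. Since $V$ contains $\mathbb Z^2$, it is not hyperbolic, so $n^2\preceq\delta_V$ by Gromov's gap theorem. Guba [G1] proved $\delta_V\preceq n^{11}$ in 2000. The best previous bound is $\delta_V\preceq n^6$, proved by Lorrain [L] in 2026. For the Higman–Thompson groups $V_{d,r}$, Weis [W] recently proved polynomial bounds on the homological filling functions.

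**Theorem A.** $\delta_V(n)=O(n^2\log n)$. Consequently $\log\delta_V(n)/\log n\to2$.

This determines the exponent. It falls short of the quadratic conjecture by one logarithm, and I do not know whether that logarithm can be removed.

Theorem A follows from a sharp estimate in two parameters. Every loop in the Cayley graph of $V$ comes from a cyclic sequence of leaf-labelled binary trees in which consecutive trees differ only near the root (Section 2). Let $\mathcal A(n,N)$ be the largest area of such a loop of length at most $n$ whose trees have $N$ leaves.

**Theorem B.** There are constants $c,C>0$ such that $\mathcal A(n,N)\le C\,nN\log N$ for all $n\geq 1$ and $N\ge2$, and $\mathcal A(n,N)\ge c\,nN\log N$ whenever $N$ is large and $n\ge N\log N$.

**Theorem C.** For all $d\ge2$ and $r\ge1$ we have $\delta_{V_{d,r}}\simeq\delta_V$. In particular, $\delta_{V_{d,r}}(n)=O(n^2\log n)$.

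### Method and credits

Burillo, Cleary, Martino and Röver [BCMR, Section 4] bound word length in Houghton's groups by treating the generators as stack operations and sorting by repeated halving. Each of $P$ points is routed according to the binary digits of its destination, at total cost $O(P\log P)$. Birget [Bi] had proved the corresponding length bound for $V$.

We prove an analogous bound one dimension higher. We sort all the trees along a loop simultaneously, and the sorting paths sweep out a filling. There are two steps.

1. We extract a leaf from all the trees of a loop, at a cost per edge that is linear in the depth of the leaf (Section 3). This requires replacing a stack by a structure accessible at both ends.
2. We deform the loop so that leaves have logarithmic depth on average, by routing a sparse random family of subtrees to binary addresses (Section 4).

The two-ended structure is a randomly shifted relative of finger trees [HP]. The second step is similar in purpose to the balancing of search trees in [BCFL], though the construction is different. Averaging over random fillings is a classical device, also used in [W].

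Beyond standard facts about $V$ and $V_{d,r}$ [CFP, Br], the only input is Guba's theorem that $\delta_V$ is bounded by some polynomial.

Throughout, $C$ denotes a constant that may change from line to line. In Sections 2–4 it is absolute.

## 2. Trees and area

### Trees

A *tree on* a finite set $L$ is a rooted planar binary tree whose leaves are labelled bijectively by $L$. A *subtree* consists of a vertex and all its descendants, and is regarded as a labelled tree. Its *depth* is the distance from that vertex to the root.

Write $T\wedge T'$ for the tree with left subtree $T$ and right subtree $T'$. We allow the empty tree, with the convention
$$\varnothing\wedge T=T\wedge\varnothing=T.$$
The *restriction* $T|_S$ is obtained by replacing all leaves outside $S$ by $\varnothing$. Restriction commutes with $\wedge$ and does not increase depths. We write $T\setminus U$ for the restriction of $T$ to the leaves that are not in $U$.

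A tree is *assembled from* a list of trees, some possibly empty, if it is obtained by combining them with $\wedge$ in some order and with some bracketing. For trees $T,T'$ on $L$, let $\rho(T,T')$ be the least $k\ge0$ such that both are assembled from one list of $k+1$ trees.

The shortest such list consists of the maximal common subtrees. So $\rho(T,T')$ is also the number of subtrees of $T$ that are not subtrees of $T'$. From the definition,
$$\rho(T|_S,T'|_S)\le\rho(T,T'),\qquad \rho(W\wedge T,W\wedge T')\le\rho(T,T')+1,\tag{1}$$
and likewise with $W$ on the right.

Let $\Gamma(L)$ be the graph whose vertices are the trees on $L$, with distinct trees adjacent when $\rho\le3$. Write $\operatorname{dist}$ for its path metric. Paths and loops may pause at a vertex.

### The group

Let $\alpha_T(x)$ be the binary address of the leaf $x$ in $T$. For trees $T,T'$ on $L$, let $[T,T']$ be the homeomorphism of $\{0,1\}^{\mathbb N}$ given by
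$$\alpha_T(x)\xi\longmapsto\alpha_{T'}(x)\xi\qquad(x\in L).$$
These homeomorphisms form $V$. We use right actions, so $[T,T'][T',T'']=[T,T'']$. Also, $[T,T']=1$ only if $T=T'$.

Let $X$ be the finite set of elements given by pairs of trees with at most four leaves. It contains the standard generators of $V$ [CFP], and it contains $[T,T']$ whenever $\rho(T,T')\le3$. After fixing a tree $T_*$ on $L$, the map $T\mapsto[T_*,T]$ embeds $\Gamma(L)$ in the Cayley graph of $(V,X)$.

### Area

We regard Cayley graphs as simple graphs. For a finitely presented group, attach a $2$-cell to every loop of length at most a fixed constant, large enough to give a simply connected complex. Areas are measured in this complex, which gives the usual Dehn function up to $\simeq$. Put $\delta=\delta_V$. The number $\mathcal A(n,N)$ is the largest area of a loop of length at most $n$ in $\Gamma(L)$, where $|L|=N$. Fillings need not stay in $\Gamma(L)$.

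Fix a Cayley graph geodesic between each unordered pair of vertices. Every cyclic sequence of vertices then determines a loop, and so has an area. We repeatedly use the following standard inequality. If an annulus is divided into discs, the area of one boundary loop is at most the area of the other plus the areas of the boundaries of the discs.

**Lemma 1.** Every loop of length $n$ in the Cayley graph of $V$ is a translate of a loop in some $\Gamma(L)$ with $2\le|L|\le3n+2$.

*Proof.* Let the loop be labelled $s_1\cdots s_n$, and start with a two-leaf tree $T_0$. Suppose that $s_i=[T_{i-1},T_i]$ and $\rho(T_{i-1},T_i)\le3$ for $i\le k$. Splitting the same leaf in all the trees neither changes these elements nor increases $\rho$. After at most three such splittings, $T_k$ refines the domain tree of $s_{k+1}$. Then $s_{k+1}=[T_k,T_{k+1}]$ for some $T_{k+1}$ with $\rho(T_k,T_{k+1})\le3$. At the end $[T_0,T_n]=1$, so $T_n=T_0$. ∎

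**Lemma 2.**

(a) If $U$ is a subtree of $T$ at depth $p$, then $\operatorname{dist}\big(T,\,U\wedge(T\setminus U)\big)\le2p$.

(b) $\operatorname{dist}(T,T')\le4(\rho(T,T')+1)^2$.

*Proof.* (a) Let $U=U_0,U_1,\dots,U_p=T$ be the subtrees containing $U$, in increasing order. Let $S_i$ be the sibling of $U_{i-1}$. Push the siblings onto a stack by setting $Z_p=\varnothing$ and $Z_j=S_{j+1}\wedge Z_{j+1}$. Put
$$A_j=U_j\wedge Z_j,\qquad B_j=U\wedge(A_j\setminus U).$$
Both $A_j$ and $A_{j+1}$ are assembled from $U_j,S_{j+1},Z_{j+1}$. By (1), the sequence
$$T=A_p,\ \dots,\ A_0=B_0,\ \dots,\ B_p=U\wedge(T\setminus U)$$
is a path in $\Gamma(L)$.

(b) Let $T,T'$ be assembled from $W_0,\dots,W_k$. Apply (a) to $W_0,\dots,W_k$ in turn. Each has depth at most $k$ when its turn comes. Starting from either $T$ or $T'$, we reach $W_k\wedge(W_{k-1}\wedge(\cdots\wedge W_0))$ in at most $2k(k+1)$ steps. ∎

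## 3. Area is bounded by total depth

From now on $|L|=N\ge2$, so every leaf has depth at least $1$.

**Lemma 3.** Let $\gamma=(T_t)_{t\in\mathbb Z/n}$ be a cyclic sequence of trees on $L$ with $\rho(T_t,T_{t+1})\le4$. Let $x\in L$ and $\gamma'=(x\wedge(T_t\setminus x))_t$. Then
$$\operatorname{Area}(\gamma)\le\operatorname{Area}(\gamma')+C\sum_t\operatorname{depth}_{T_t}(x).$$

*Proof.* We follow Lemma 2(a), but store the siblings differently. Changing $j$ alters one end of the list $S_{j+1},\dots,S_p$, while changing $t$ alters the other. Both ends must therefore be accessible.

**Blocks.** Choose a Haar-random $2$-adic integer $\theta$. For $i\in\mathbb Z$, let $\nu(i)$ be the $2$-adic valuation of $i+\theta$. Then $\mathbb P(\nu(i)\ge k)=2^{-k}$, and almost surely every $\nu(i)$ is finite.

A *block of rank* $k\geq 0$ is an integer interval $(u,u+2^k]$ with $\nu(u)\ge k$. For such a block, also $\nu(u+2^k)\ge k$. The blocks of rank $k$ partition $\mathbb Z$, and each block of rank $k+1$ is the union of two of them.

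Every finite interval is the disjoint union of the maximal blocks it contains. At most two of these have any given rank: if there were three, the parent of the middle one would also lie in the interval.

**The homotopy.** Let $x$ have depth $p$ in a tree $T$. Define $x=U_0,\dots,U_p=T$ and $S_1,\dots,S_p$ as in Lemma 2. For blocks $I\subseteq(0,p]$, define
$$S_{\{i\}}=S_i,\qquad S_I=S_{I'}\wedge S_{I''},$$
where $I',I''$ are the left and right halves of $I$.

Fix $0\le j\le p$. Let $P_k$ be the $\wedge$-product, from left to right, of the trees $S_I$ over the maximal blocks $I$ of $(j,p]$ that have rank $k$. If there are none, put $P_k=\varnothing$. Define
$$A_j(T)=U_j\wedge\big(P_0\wedge(P_1\wedge(P_2\wedge\cdots))\big).$$
Thus $A_p(T)=T$. Put $A_j(T)=T$ for $j>p$, and put $B_j(T)=x\wedge(A_j(T)\setminus x)$ for all $j$.

Applying the maps $A_N,\dots,A_0=B_0,\dots,B_N$ to $\gamma$ gives the rows of an annular grid. Its first row is $\gamma$ and its last row is $\gamma'$.

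**The squares.** Fix $T=T_t$ and $T'=T_{t+1}$, and use primes for the data of $T'$. Consider the square with corners
$$A_j(T),\quad A_{j+1}(T),\quad A_{j+1}(T'),\quad A_j(T'),\tag{2}$$
and the corresponding square with $B$ in place of $A$. If $j\ge\max(p,p')$, both have area $0$. We show that otherwise their expected areas are bounded by an absolute constant.

Let $T,T'$ be assembled from nonempty trees $W_0,\dots,W_m$, with $m\le4$ and $x\in W_0$. Let $e$ be the depth of $x$ in $W_0$. Then:

- $e\le p,p'\le e+4$;
- $U_i=U_i'$ and $S_i=S_i'$ for $i\le e$;
- each $S_i$ or $S_i'$ with $i>e$ is assembled from some of $W_1,\dots,W_m$.

Put
$$v=\max\{\nu(i):i\in\{j,j+1,e,e+1,\dots,e+4\}\}.$$

*Claim.* The four trees (2) are assembled from one list of at most $2v+9$ trees.

If $j\ge e$, the list $W_0,\dots,W_m$ works. So suppose $j<e$. The four trees are built using the intervals $(a,c]$ with $a\in\{j,j+1\}$ and $c\in\{p,p'\}$. All four intervals contain $J=(j+1,e]$.

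Let $(u,u']$ be a block of rank greater than $v$ inside one of these intervals. Then $u\ge j$, $u'\le e+4$, and $\nu(u),\nu(u')>v$. By the definition of $v$, we get $u>j+1$ and $u'<e$. So the block lies in $J$.

The four intervals and $J$ therefore have the same maximal blocks of rank greater than $v$. Hence the tail
$$H=P_{v+1}\wedge(P_{v+2}\wedge\cdots)$$
is the same in all four trees. Every other maximal block of $(a,c]$ is a disjoint union of maximal blocks of $J$ of rank at most $v$ and of singletons outside $J$. So all four trees are assembled from
$$U_j,\quad S_{j+1},\quad W_1,\dots,W_m,\quad H,$$
together with the trees $S_I$ for the maximal blocks $I$ of $J$ of rank at most $v$. This list has at most $7+2(v+1)$ members, which proves the claim.

By the claim, (1) and Lemma 2(b), both squares have perimeter at most $16(2v+10)^2$. Also $\mathbb P(v\ge k)\le7\cdot2^{-k}$. Each square therefore has expected area at most
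$$\sum_{k\ge0}7\cdot2^{-k}\,\delta\big(16(2k+10)^2\big).$$
This is finite because $\delta$ is polynomially bounded [G1].

Between times $t$ and $t+1$, at most $2(p+p')$ squares contribute. Sum over $t$ and take expectations in the annulus inequality. ∎

Put $\Lambda(T)=\sum_{x\in L}\operatorname{depth}_T(x)$.

**Proposition 4.** Every loop $\gamma=(T_t)_{t\in\mathbb Z/n}$ in $\Gamma(L)$ satisfies
$$\operatorname{Area}(\gamma)\le C\sum_t\Lambda(T_t).$$

*Proof.* Write $L=\{x_1,\dots,x_N\}$. Put $K_0=\varnothing$ and $K_s=x_s\wedge K_{s-1}$, and let
$$\gamma_s=\big(K_s\wedge(T_t\setminus K_s)\big)_t.$$
Then $\gamma_0=\gamma$ and $\gamma_N$ is constant. By (1), consecutive terms of each $\gamma_s$ satisfy $\rho\le4$.

The depth of $x_s$ in the $t$-th term of $\gamma_{s-1}$ is at most $1+\operatorname{depth}_{T_t}(x_s)$. So, at cost at most $C\sum_t\operatorname{depth}_{T_t}(x_s)$, Lemma 3 replaces $\gamma_{s-1}$ by
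$$\big(x_s\wedge(K_{s-1}\wedge(T_t\setminus K_s))\big)_t.$$
Each term of this sequence satisfies $\rho\le2$ with the corresponding term of $\gamma_s$. We therefore reach $\gamma_s$ using $n$ more squares of bounded perimeter. Now sum over $s$. ∎

Since $\Lambda(T)\le N^2$, Lemma 1 and Proposition 4 already give
$$\delta(m)\le Cm^3.\tag{3}$$

## 4. Balancing a loop

Let $\gamma=(T_t)_{t\in\mathbb Z/n}$ be a loop in $\Gamma(L)$, and put $b=\lceil\log_2N\rceil$. We prove that
$$\operatorname{Area}(\gamma)\le CnNb.\tag{4}$$
If $n\le b$, this follows from (3), since $b\le N$. So assume $n>b$.

### 4.1 Runs and pages

A *run* is a pair $(Y,I)$, where $Y$ is a tree with at least two leaves and $I$ is a maximal nonempty arc of $\mathbb Z/n$ throughout which $Y$ is a subtree of $T_t$. The arc may be all of $\mathbb Z/n$. The run is *alive* at the times in $I$. It *changes at step $t$* if it is alive at exactly one of $t,t+1$.

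We use three immediate facts.

- Exactly $N-1$ runs are alive at each time.
- At each step, at most three runs end and at most three begin.
- Each run changes at no more than two steps.

Fix a tree $\Theta$ on $L$ whose leaves all have depth at most $b$. Its leaves will serve as storage addresses. The *slot* of a tree $Y$ with at least two leaves is the label of the leftmost leaf of its right subtree. Distinct subtrees of one tree have distinct slots, because $Y$ is the lowest common ancestor of its slot and the preceding leaf.

Let $M$ be a set of runs. Call a subtree of $T_t$ *marked* if its run at time $t$ belongs to $M$. Assign each leaf of $T_t$ to the smallest marked subtree containing it, if there is one. Then make the following definitions.

- The *page* of a marked subtree $Y$ is the restriction of $Y$ to the leaves assigned to $Y$.
- The *residue* is the restriction of $T_t$ to the unassigned leaves.
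- The *memory* is obtained from $\Theta$ by substituting the page of each marked $Y$ for the slot of $Y$, and $\varnothing$ for every other leaf.

Set
$$T_t^M=\text{residue}\wedge\text{memory}.$$
This is a tree on $L$, and $T_t^\varnothing=T_t$.

For a subtree $Y$ of $T_t$, possibly a leaf, let $h_t(Y)$ be the distance from $Y$ to its nearest marked proper ancestor. If there is none, let $h_t(Y)$ be the depth of $Y$. Then
$$\operatorname{depth}_{T_t^M}(x)\le1+b+h_t(x)\qquad(x\in L).\tag{5}$$
Let $\mu_t\le6$ be the number of runs in $M$ that change at step $t$.

**Lemma 5.** $\operatorname{dist}(T_t^M,T_{t+1}^M)\le C(1+b\mu_t)$.

*Proof.* Let $W_0,\dots,W_m$, with $m\le3$, be the maximal common subtrees of $T_t$ and $T_{t+1}$. Their subtrees are marked in the same way at both times, and the marked ones have the same pages and slots at both times. Let $\Omega$ be the memory formed from these pages alone. Let $W_i^\circ$ be the restriction of $W_i$ to the leaves that lie in no marked subtree of $W_i$, counting $W_i$ itself as a subtree.

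At either time, the leaves of $W_i^\circ$ are all assigned to the same subtree, or are all unassigned. So the residue and each remaining page are assembled from some of the $W_i^\circ$. There are at most three remaining pages at each time, and $\mu_t$ at the two times together.

In each of $T_t^M$ and $T_{t+1}^M$, move the nonempty remaining pages to the top one at a time, using Lemma 2(a). Each move has length at most $2(b+3)$. The two resulting trees are both assembled from $W_0^\circ,\dots,W_m^\circ,\Omega$. By Lemma 2(b), they are a bounded distance apart. ∎

Fix a geodesic in $\Gamma(L)$ between each pair of vertices. Let $\gamma^M$ be the loop in $\Gamma(L)$ that joins the trees $T_t^M$ by these geodesics. Up to pauses, $\gamma^\varnothing=\gamma$.

### 4.2 Random marking

Now put each run into $M$ independently with probability $1/b$. From here on, $h_t$ and $\mu_t$ refer to this random set. Estimates (6) and (7) below hold unconditionally, and also after conditioning on any one specified run belonging to $M$.

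If $h_t(Y)>i$, then the first $i$ proper ancestors of $Y$ are unmarked. This has probability at most $(1-1/b)^i$. Comparison with a geometric random variable gives
$$\mathbb E\,h_t(Y)\le b,\qquad \mathbb E\,h_t(Y)^3\le6b^3.\tag{6}$$

Next let $J$ be a window of at most $b$ consecutive steps. At most $6b$ runs change in $J$, each at most twice. So $\sum_{t\in J}\mu_t$ is stochastically dominated by $2(1+Z)$, where $Z$ is binomial with parameters $6b$ and $1/b$. Since $\mathbb E\,2^Z=(1+1/b)^{6b}\le \exp(6)$, we get
$$\mathbb E\Big(\sum_{t\in J}\mu_t\Big)^3\le C.\tag{7}$$

### 4.3 Filling the balanced loop

By Lemma 5, the $t$-th segment of $\gamma^M$ has length at most $C(1+b\mu_t)$, which is $O(b)$. An edge of $\Gamma(L)$ changes the depth of each leaf by at most $3$. By (5), every tree on this segment therefore satisfies
$$\Lambda\le CNb+\sum_xh_t(x).$$
Proposition 4 gives
$$\operatorname{Area}(\gamma^M)\le C\sum_t(1+b\mu_t)\Big(Nb+\sum_xh_t(x)\Big).$$

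We have $\mathbb E\mu_t\le6/b$ and $\mathbb E\,h_t(x)\le b$. Summing over the at most six runs $R$ that change at step $t$, the conditional form of (6) gives
$$\mathbb E[\mu_th_t(x)]=\sum_R\frac1b\,\mathbb E[h_t(x)\mid R\in M]\le6.$$
Hence
$$\mathbb E\operatorname{Area}(\gamma^M)\le CnNb.\tag{8}$$

### 4.4 Reaching the balanced loop

List all runs as $R_1,\dots,R_k$, in a fixed order in which the number of leaves is non-increasing. Let $Y_s$ be the tree of $R_s$, and put $M_s=M\cap\{R_1,\dots,R_s\}$. We pass from $\gamma$ to $\gamma^M$ through the loops $\gamma^{M_s}$.

We have $T_t^{M_{s-1}}=T_t^{M_s}$ unless $R_s\in M$ and $R_s$ is alive at $t$. Suppose that both conditions hold. By the choice of order, $M_{s-1}$ marks no subtree of $Y_s$, and it marks the same proper ancestors of $Y_s$ as $M$ does. It follows that:

- $Y_s$ is a subtree of $T_t^{M_{s-1}}$, at depth at most $1+b+h_t(Y_s)$;
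- $Y_s$ is a whole page of $T_t^{M_s}$, at depth at most $1+b$;
- deleting $Y_s$ from these two trees gives the same tree.

Applying Lemma 2(a) to both trees gives
$$\operatorname{dist}\big(T_t^{M_{s-1}},T_t^{M_s}\big)\le C\big(b+h_t(Y_s)\big).\tag{9}$$

Divide the $n$ steps into $\lceil n/b\rceil\le2n/b$ windows of at most $b$ steps each. At every window endpoint $t$, join $T_t^{M_{s-1}}$ to $T_t^{M_s}$ by a geodesic. This divides the annulus between $\gamma$ and $\gamma^M$ into cells, one for each run $R_s$ and each window $J$.

Such a cell has area $0$ unless $R_s\in M$ and $R_s$ is alive at some time of $J$, endpoints included. Indeed, otherwise its boundary is a path followed by its reverse. For each window, at most $N-1+3b\le4N$ runs are alive at some time of the window.

Fix such a run $R_s$, and let $t',t''$ be the endpoints of $J$. Apply Lemma 5 to the subsets $M_{s-1}$ and $M_s$ of $M$, and use (9). The perimeter of the cell is at most
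$$C\Big(b+b\sum_{t\in J}\mu_t+h_{t'}(Y_s)+h_{t''}(Y_s)\Big),$$
where an $h$-term is omitted if $R_s$ is not alive at that time.

By (3), (6) and (7), the expected area of the cell, conditional on $R_s\in M$, is at most $Cb^3$. Its unconditional expected area is therefore at most $Cb^2$. So the expected total area of all the cells is at most
$$\frac{2n}{b}\cdot4N\cdot Cb^2=O(nNb).$$

Together with (8), this proves (4), which is the upper bound in Theorem B. By Lemma 1, every loop of length $n$ can be realised with $N\le3n+2$, so **Theorem A follows**. ∎

## 5. A retraction, and sharpness

The next lemma lets us use maps defined only on $\Gamma(L)$, even though fillings may leave that graph.

**Lemma 6.** Let $G$ be a finitely presented group with a fixed word metric, and let $\kappa\ge3$. Let $f$ map the vertices of $\Gamma(L)$ to $G$, sending adjacent vertices to elements at distance at most $\kappa$. If $\gamma$ is a cyclic sequence of $n$ trees on $L$ whose consecutive terms satisfy $\rho\le\kappa$, then
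$$\operatorname{Area}_G(f(\gamma))\le C\big(\operatorname{Area}_V(\gamma)+n\big).$$
Here $C$ depends on $G$ and $\kappa$, but not on $L$ or $f$.

*Proof.* We construct a retraction of the Cayley graph of $V$ onto $\Gamma(L)$.

Let $P$ be a finite labelled set of distinct points of $\{0,1\}^{\mathbb N}$. Define its compressed binary trie $\tau(P)$ as follows. If $|P|\le1$, it is the empty tree or a single labelled leaf. Otherwise
$$\tau(P)=\tau(P_0)\wedge\tau(P_1),\qquad\text{where }P_\beta=\{\xi:\beta\xi\in P\}.$$
The recursion terminates because the points are distinct. The displayed identity also holds when $|P|\le1$.

For $g\in V$, let $P(g)$ consist of the points $(\alpha_{T_*}(x)0^\infty)g$, labelled by $x\in L$. Put $\pi(g)=\tau(P(g))$. Then $\pi([T_*,T])=T$.

A generator $s\in X$ acts by prefix replacement on a partition into at most four cones, with prefixes $\beta_i$ say. Both $\pi(g)$ and $\pi(gs)$ are assembled from the trees $\tau(P(g)_{\beta_i})$. So they are equal or adjacent.

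Thus $f\circ\pi$ is a $\kappa$-Lipschitz extension of $f$ to all of $V$. Apply it to a filling of $\gamma$. Each cell becomes a loop of bounded length. By Lemma 2(b), the image of the boundary differs from $f(\gamma)$ by $n$ loops of bounded length. ∎

*Proof of the lower bound in Theorem B.* Partition $L=L_1\sqcup L_2$ with $|L_i|\ge\lfloor N/2\rfloor$. We use the counting argument of [Bi, BCMR]. The graph $\Gamma(L_i)$ is connected, has degree at most $|X|$, and has at least $|L_i|!$ vertices. So there is an absolute constant $0<\varepsilon\le1/400$ such that, for large $N$, there are geodesics
$$P_0,\dots,P_\ell\ \text{ in }\Gamma(L_1),\qquad Q_0,\dots,Q_\ell\ \text{ in }\Gamma(L_2),\qquad \ell=\lfloor\varepsilon N\log N\rfloor.$$

Define $f:\Gamma(L)\to\mathbb Z^2$ by
$$f(T)=\big(\operatorname{dist}(P_0,T|_{L_1}),\ \operatorname{dist}(Q_0,T|_{L_2})\big).$$
By (1), each coordinate is $1$-Lipschitz. Also $f(P_i\wedge Q_j)=(i,j)$.

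Let $(i,j)$ travel around the boundary of $[0,\ell]^2$. By (1) and Lemma 2(b), consecutive trees $P_i\wedge Q_j$ can be joined by paths of length at most $100$. This gives a loop of length at most $400\ell$ whose image has signed area $\ell^2+O(\ell)$.

For $n\ge N\log N$, traverse this loop $\lfloor n/(400\ell)\rfloor\ge n/(800\ell)$ times. The result has length at most $n$, and its image has signed area $\Omega(n\ell)$. Signed area in $\mathbb Z^2$ is at most a constant times filling area. Lemma 6 now gives $\mathcal A(n,N)\ge c\,nN\log N$ for large $N$. ∎

These examples have $N\log N\le n$, so they are consistent with the quadratic conjecture.

## 6. Higman–Thompson groups

In this section, constants may depend on $d$ and $r$. Elements of $V_{d,r}$ are represented by pairs $[F,F']$ of ordered $d$-ary forests with $r$ roots and the same leaf labels, modulo splitting the same leaf in both forests. The group is finitely presented [Br]. Splitting a root gives $V_{d,r}\cong V_{d,r+d-1}$.

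Call two forests *$k$-close* if both are assembled from one list of at most $k$ $d$-ary trees. For fixed $k$, such pairs represent only finitely many elements. For large enough $k$ these elements generate the group. The proof of Lemma 1 then represents every loop by a cyclic sequence of forests in which consecutive terms are $k$-close.

Encode a $d$-ary forest $F$ as a binary tree $E(F)$ as follows. Replace every vertex with children $U_1,\dots,U_d$ by
$$(\cdots(U_1\wedge U_2)\wedge\cdots)\wedge U_d,$$
and join the roots with the same left bracketing. The map $E$ sends $k$-close forests to trees with $\rho<k$. It is compatible with splitting leaves, so $[F,F']\mapsto[E(F),E(F')]$ is a homomorphism $V_{d,r}\to V$.

**Proof that $\delta_{V_{d,r}}\preceq\delta_V$.** We may assume $1\le r\le d-1$. For a nonempty binary tree, define a $d$-ary forest recursively. Put $D(x)=(x)$ for a leaf $x$. To form $D(T\wedge T')$, concatenate $D(T)$ and $D(T')$. If the result has at least $d$ roots, join the first $d$ under a new vertex. Induction gives three properties.

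- The number of roots of $D(T)$ lies between $1$ and $d-1$, and is congruent to the number of leaves modulo $d-1$.
- $D(E(F))=F$ for every forest $F$ with at most $d-1$ roots.
- If $T$ is assembled from nonempty trees $W_i$, then $D(T)$ is assembled from the trees of the forests $D(W_i)$. Hence $D$ sends adjacent trees to $4(d-1)$-close forests.

Let $(F_t)$ represent a loop of length $n$ in $V_{d,r}$, with leaf set $L$. Then $|L|\equiv r\pmod{d-1}$, so $D(T)$ has exactly $r$ roots for every tree $T$ on $L$. The map $f(T)=[F_0,D(T)]$ satisfies the hypothesis of Lemma 6, with a constant independent of $L$. Applying that lemma to $(E(F_t))$ shows that the original loop has area at most $C(\delta_V(Cn)+n)$.

**Proof that $\delta_V\preceq\delta_{V_{d,r}}$.** Give each $x\in L$ its own dummy labels $x^{(2)},\dots,x^{(d-1)}$. We define a forest $\Psi(T)$ with $d-1$ roots, starting from $\Psi(x)=(x,x^{(2)},\dots,x^{(d-1)})$. If $\Psi(T)=(U_1,\dots,U_{d-1})$ and $\Psi(T')=(U_1',\dots,U_{d-1}')$, put
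$$\Psi(T\wedge T')=\big(\langle U_1,U_1',\dots,U_{d-1}'\rangle,\ U_2,\dots,U_{d-1}\big),$$
where $\langle\cdots\rangle$ joins $d$ trees under a new vertex. Let $\Psi^+(T)$ be $\Psi(T)$ followed by $r$ further fixed dummy leaves.

By induction, $E(\Psi^+(T))|_L=T$. Also, $\Psi^+$ sends adjacent trees to $(4(d-1)+r)$-close forests.

Let $\gamma$ be a loop of length $n$ in $\Gamma(L)$. Then $\Psi^+(\gamma)$ gives a loop of length $O(n)$ in $V_{d,r+d-1}$. Fill it and apply the homomorphism induced by $E$. This gives
$$\operatorname{Area}_V\big(E(\Psi^+(\gamma))\big)\le C\big(\delta_{V_{d,r+d-1}}(Cn)+n\big).$$
Now apply Lemma 6 on the enlarged label set, with $G=V$ and $f(T)=[T_*,T|_L]$. It gives a bound of the same form for $\operatorname{Area}_V(\gamma)$. By Lemma 1 and the isomorphism $V_{d,r+d-1}\cong V_{d,r}$, this completes the proof of Theorem C. ∎
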